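\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\DD}{{\cal D}}
\newcommand{\EE}{{\cal E}}
\newcommand{\HH}{{\cal H}}
\newcommand{\KK}{{\cal K}}
\newcommand{\LL}{{\cal L}}
\newcommand{\NN}{{\cal N}}
\newcommand{\PP}{{\cal P}}
\newcommand{\WW}{{\cal W}}
\newcommand{\PPPP}{{\mathfrak P}}
\newcommand{\LLLL}{{\mathfrak L}}
\newcommand{\eeta}{{\boldsymbol\eta}}
\newcommand{\zzeta}{{\boldsymbol\zeta}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{{\textup d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\lspan}{span}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ker}{Ker}
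\DeclareMathOperator{\Ran}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Exponential mixing for dissipative PDEs with bounded degenerate noise of arbitrary time regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Markovian random dynamical systems on a compact subset of a Hilbert space. We prove that an irreducible $C^1$ system has a spectral gap on H\"older functions as soon as the part of its linearisation that the noise cannot control contracts in the logarithmic mean. This extends a theorem of Kuksin, Nersesyan, and Shirikyan, removing analyticity, decomposability of the noise, Lipschitz continuity of the densities, and almost sure controllability. We then show that, for dissipative semilinear parabolic equations, the contraction property follows from H\"ormander's bracket condition, provided that the law of the force is continuous along a dense set of directions. No observability or roughness of the paths is needed. In particular, the 2D Navier--Stokes system is exponentially mixing at every viscosity under bounded forces that act on four Fourier modes and may be infinitely smooth in time. The main tool is a Lipschitz estimate for the uncontrollable solutions of the adjoint equation, derived from the multiplicative ergodic theorem.

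\smallskip
\noindent
{\bf AMS subject classifications:} 35Q30, 35Q56, 37A25, 37H15, 37L55, 93B05

\smallskip
\noindent
{\bf Keywords:} exponential mixing, degenerate noise, H\"ormander's condition, Navier--Stokes system, Ginzburg--Landau equation, multiplicative ergodic theorem
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
When a random force acts on a few Fourier modes of a dissipative PDE, mixing at small viscosity depends on the ability of the nonlinearity to pass the randomness to the other modes. The existing proofs detect this transfer through the irregularity of the force in time. The purpose of this paper is to show that the irregularity is not needed.

We begin with the two model equations of Kuksin, Nersesyan, and Shirikyan~\cite{KNS}, posed on the torus $\T^d=\R^d/2\pi\Z^d$. For each of them we fix a finite-dimensional real space~$\HH$ in which the force takes its values.
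\begin{description}
\item[2D Navier--Stokes system:]
\begin{equation}\label{NS}
\p_tu+\langle u,\nabla\rangle u-\nu\Delta u+\nabla p=\eta(t,x),\quad \diver u=0,\quad x\in\T^2.
\end{equation}
Here $u$ has zero mean value, and $\HH$ is spanned by the four fields $l^\bot\cos\langle l,x\rangle$, $l^\bot\sin\langle l,x\rangle$ with $l=(1,0)$ and $l=(1,1)$.
\item[3D Ginzburg--Landau equation:]
\begin{equation}\label{CGL}
\p_tu-(\nu+i)\Delta u+\beta u+ic|u|^{2m}u=\eta(t,x),\quad x\in\T^3.
\end{equation}
Here $\beta,c>0$, $m\in\{1,2\}$, and $\HH$ is spanned by $1$, $\cos x_j$, $\sin x_j$, $j=1,2,3$.
\end{description}
Let $J=[0,1]$, and let $\{e_j\}$ be an \emph{arbitrary} orthonormal basis of $L^2(J,\HH)$. On the interval $[k-1,k)$, the force is a time shift of
\begin{equation}\label{series}
\eta_k=\sum_{j=1}^\infty b_j\xi_{jk}e_j,\qquad b_j\ne0,\quad \sum_{j=1}^\infty b_j^2<\infty.
\end{equation}
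The random variables $\xi_{jk}\in[-1,1]$ are independent. Their laws do not depend on~$k$, are absolutely continuous, and contain the origin in their supports.

\begin{theorem}\label{MT}
For each of Eqs.~\eqref{NS}, \eqref{CGL} and every $\nu>0$, the Markov chain $\{u(k)\}$ has exactly one stationary measure~$\mu_\nu$ on the Sobolev space~$H^2$, and there is $\gamma>0$ such that
\begin{equation}\label{mixPDE}
\|\DD(u(k))-\mu_\nu\|_L^*\le Ce^{-\gamma k},\quad k\ge0,
\end{equation}
uniformly for $u(0)$ in any bounded subset of~$H^2$. Moreover, there is an integer~$N_0$, depending on~$\nu$ and the other data, such that the same holds when the series~\eqref{series} is truncated after $N\ge N_0$ terms.
\end{theorem}

In~\cite{KNS}, the paths of the force are required to be \emph{observable}, a property which is verified there for series with a dense set of jumps. A continuous path is never observable. In Theorem~\ref{MT}, one may take $e_j\in C_0^\infty((0,1),\HH)$ and rapidly decaying~$b_j$, so that $\eta$ is infinitely smooth in~$(t,x)$.

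Theorem~\ref{MT} follows from two general results. The first, Theorem~\ref{main}, strengthens the main theorem of~\cite{KNS}. It applies to $C^1$ maps and arbitrary compactly supported noise, and its controllability hypothesis concerns only the exponential growth rate of what cannot be controlled. For a natural class of systems with finite-dimensional noise, its hypotheses are also necessary (Proposition~\ref{converse}). The second, Theorem~\ref{horm}, verifies the controllability hypothesis for parabolic equations under H\"ormander's condition. The weaker hypothesis is essential to the argument: we do not prove that the linearised equation is approximately controllable along the trajectories driven by~\eqref{series}.

\subsubsection*{Earlier results}
For forces acting on all determining modes, see the book~\cite{KS-book}. Highly degenerate white noise was treated by Hairer and Mattingly~\cite{HM06,HM11} and, for non-polynomial equations, by Gerasimovi\v{c}s and Hairer~\cite{GH}; see~\cite{PZZ} for jump noise. The theory for bounded degenerate noise is due to~\cite{KNS}. Its dissipativity hypothesis was relaxed in~\cite{KNS2}. Kuksin and Zhang~\cite{KZ} replaced analyticity by $C^2$ smoothness when the linearisation is controllable at every point. Chen, Xiang, and Zhang~\cite{CXZ} allowed the derivative to be a contraction plus a compact operator. These papers assume Lipschitz densities and almost sure approximate controllability in one step. Their abstract criteria, restricted to the compact invariant set, are special cases of Theorem~\ref{main}.

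Two other developments go in directions that we do not pursue. Kuksin and Shirikyan~\cite{KS25} and Gao and Kuksin~\cite{GK} treat correlated noise. The latter paper admits continuous forces, but requires controllability of the determining modes along every trajectory. Lian, Liu, and Lu~\cite{LLL} and Liu and Lu~\cite{LL} treat Gaussian noise, assuming that the Malliavin derivative has dense range almost surely. Our Section~\ref{s2} shares with these two papers and with~\cite{KNS} the use of finite-rank controls, and a residual with negative mean logarithm appears in~\cite{LLL}. To our knowledge, mixing at arbitrary viscosity with a fixed finite set of forced modes was not known for any force that is smooth in time.

One natural question remains open. We do not know whether $N_0$ in Theorem~\ref{MT} can be taken independent of~$\nu$, nor whether the theorem holds for kick forces with values in~$\HH$.

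\medskip
Section~\ref{s1} contains the abstract statements, and Section~\ref{s2} the proof of the main one. In Section~\ref{s3}, we study uncontrollable solutions of the adjoint equation. Parabolic PDEs are treated in Section~\ref{s4}, and the sharpness of the hypotheses in Section~\ref{s5}. The Appendix contains a lemma on shifts of measures.

\subsubsection*{Notation and conventions}
All spaces are real and separable, and $(\cdot,\cdot)$ and $\|\cdot\|$ refer to the Hilbert space~$H$. We write $\DD(\xi)$ for the law of~$\xi$ and $\PP(X)$ for the set of Borel probability measures on~$X$. For a real function~$f$, we put
$$
\osc f=\sup f-\inf f,\qquad [f]_\alpha=\sup_{u\ne u'}\frac{|f(u)-f(u')|}{\|u-u'\|^\alpha}.
$$
By McShane's formula, a function on a subset of a normed space extends to the whole space with the same seminorm~$[f]_\alpha$. The dual-Lipschitz distance $\|\mu-\mu'\|_L^*$ is the supremum of $\int f\,\dd(\mu-\mu')$ over $\sup|f|+[f]_1\le1$. For a finite signed measure~$\lambda$, we denote by $|\lambda|$ its total variation norm and by $\tau_h\lambda$ its image under the shift by~$h$. We use without comment the fact that a $C^1$ map is Lipschitz in some neighbourhood of any compact subset of its domain.

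\section{Mixing for random dynamical systems}\label{s1}
\subsection{Setting of the problem}
Let $H$ be a Hilbert space, $E$ a Banach space, and $\{\eta_k\}$ a sequence of i.i.d.\ random variables in~$E$ whose law~$\ell$ has a compact support~$\KK$. We study the system
\begin{equation}\label{RDS}
u_k=S(u_{k-1},\eta_k),\quad k\ge1,
\end{equation}
on a compact set $X\subset H$ such that $S(X\times\KK)\subset X$. We write $u_n=S_n(u_0,\eeta)$, where $\eeta=(\eta_1,\dots,\eta_n)$ has the law $\ell_n=\ell^{\otimes n}$. The Markov operators are denoted by $\PPPP_k$ and~$\PPPP_k^*$.

The measure~$\ell$ is said to be \emph{continuous along} $e\in E$ if $|\tau_{te}\ell-\ell|\to0$ as $t\to0$; see~\cite{Bog}. By the triangle inequality, such vectors form a vector space. We fix any subspace~$\EE$ of it, which need not be closed, dense, or non-zero. For the series~\eqref{series}, one can take $\EE=\lspan\{e_j\}$, because shifts are continuous in~$L^1(\R)$.

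The vectors of~$\EE$ will serve as controls. The best contraction that they can achieve in the linearised system is
\begin{equation}\label{rho}
\rho_n(u,\eeta)=\inf_R\bigl\|D_uS_n(u,\eeta)+D_\eeta S_n(u,\eeta)R\bigr\|_{\LL(H)},
\end{equation}
where $R:H\to E^n$ runs over the bounded finite-rank operators with range in~$\EE^n$. Our hypotheses are as follows.
\begin{description}
\item[(A) Regularity.] {\sl The map $S$ is of class~$C^1$ in a neighbourhood of $X\times\KK$ in $H\times E$.}
\item[(B) Irreducibility.] {\sl For any $u,u'\in X$ and $\e>0$, there are $n\ge1$ and $\zzeta,\zzeta'\in\KK^n$ such that $\|S_n(u,\zzeta)-S_n(u',\zzeta')\|<\e$.}
\item[(C) Stabilisability in the mean.] {\sl For any $u\in X$, there is $n\ge1$ such that}
\begin{equation}\label{C}
-\infty\le\int_{\KK^n}\log\rho_n(u,\eeta)\,\ell_n(\dd\eeta)<0.
\end{equation}
\end{description}
The integral makes sense, since $\rho_n$ is bounded and upper semicontinuous. Hypothesis~(B) is necessary for mixing: if all trajectories converge in law to~$\mu$, then at large times they lie with positive probability in any given neighbourhood of a point of the support of~$\mu$.

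\subsection{Main results}
\begin{theorem}\label{main}
Under Hypotheses {\rm(A)--(C)}, there are $\alpha\in(0,1)$ and $C,\gamma>0$ such that
\begin{equation}\label{gap}
[\PPPP_kf]_\alpha\le Ce^{-\gamma k}[f]_\alpha\quad\text{for all $k\ge0$ and all $\alpha$-H\"older $f:X\to\R$}.
\end{equation}
Consequently, \eqref{RDS} has a unique stationary measure $\mu\in\PP(X)$, and
\begin{equation}\label{mix}
\|\PPPP_k^*\lambda-\mu\|_L^*\le C'e^{-\gamma k}\quad\text{for all $k\ge0$, $\lambda\in\PP(X)$}.
\end{equation}
\end{theorem}

Suppose that $D_\eeta S_n(u,\eeta)\EE^n$ is dense in~$H$. Then every finite-rank operator in~$H$ is a norm limit of operators of the form $D_\eeta S_n(u,\eeta)R$. Hence $\rho_n(u,\eeta)$ is the distance from $D_uS_n(u,\eeta)$ to the compact operators, that is, its essential norm. This gives the following result.

\begin{corollary}\label{cor}
Let {\rm(A)} and {\rm(B)} hold. Each of the following conditions implies \eqref{gap} and~\eqref{mix}.
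\begin{itemize}
\item[\bf(a)] The operators $D_uS$ are compact, and for any $u\in X$ there is~$n$ such that $D_\eeta S_n(u,\eeta)\EE^n$ is dense in~$H$ with positive probability.
\item[\bf(b)] The operators $D_uS$ have essential norm less than~$1$, and for any $u\in X$ the space $D_\eta S(u,\eta)\EE$ is almost surely dense in~$H$.
\end{itemize}
\end{corollary}

Either assertion contains Theorem~1.1 of~\cite{KNS}. For the applications, we need a criterion for~(C) that does not mention density at all. Let $\Omega=X\times\KK^\N$ be the compact space of sequences $\omega=(u_0,\eta_1,\eta_2,\dots)$, and let $T\omega=(u_1,\eta_2,\dots)$. For $\mu\in\PP(X)$, put $\IP_\mu=\mu\otimes\ell^{\otimes\N}$. This measure is $T$-invariant when $\mu$ is stationary. Set
$$
A_k(\omega)=D_uS(u_{k-1},\eta_k),\qquad B_k(\omega)=D_\eta S(u_{k-1},\eta_k).
$$

\begin{definition}
A sequence $\{w_k\}_{k\ge0}\subset H$ is \emph{abnormal} for~$\omega$ if
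\begin{equation}\label{abn}
w_{k-1}=A_k(\omega)^*w_k,\qquad w_k\perp B_k(\omega)\EE
\end{equation}
for all $k\ge1$. Given $\kappa>0$, we denote by $G^\kappa$ the set of those~$\omega$ that possess an abnormal sequence with $\|w_0\|=1$ and $\|w_k\|\le e^{\kappa k}$ for all~$k$.
\end{definition}

\begin{theorem}\label{dual}
Let {\rm(A)} hold, and let $D_uS$ be compact at every point of $X\times\KK$. If there is $\kappa>0$ such that $\IP_\mu(G^\kappa)=0$ for every stationary measure $\mu\in\PP(X)$, then {\rm(C)} holds.
\end{theorem}

\subsection{Why roughness of the force is not needed}
Let us describe informally how Theorem~\ref{dual} is used for an equation $\dot u=Z(u)+\eta$. Suppose that a solution $w(t)$ of the adjoint equation is known to be orthogonal to $g(u(t))$ for some vector field~$g$. To generate Lie brackets, one has to show that it is orthogonal to $Dg(u(t))\varphi$ for $\varphi\in\HH$. The usual method is to differentiate in time and to use the irregularity of~$\eta$ to separate the terms.

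We differentiate instead with respect to the force. A variation of the force can be as irregular as we like, even when the force is smooth. The obstacle is that $w$ depends on the force only measurably. However, a solution~$w$ with at most exponential growth must annihilate all rapidly decaying solutions of the linearised equation, and these form a subspace of finite codimension. It follows that $w$ is Lipschitz in the force modulo a finite-dimensional space (Lemma~\ref{lip}), and a finite-dimensional error cannot conceal a jump of the variation.

The resulting orthogonality relations resemble Goh's condition in optimal control~\cite{Goh}. In finite dimension, the conclusion corresponds to the generic controllability of the linearisation; see Coron~\cite{Cor} and Sontag~\cite{Son}.

\section{Proof of the main result}\label{s2}
We prove an inequality of Doeblin--Fortet type~\cite{DF}. As in the theory of random maps that contract on average (see~\cite{DiF}), a small H\"older exponent turns~\eqref{C} into a contraction. An exponent $\alpha<1$ has a second advantage: by Lemma~\ref{shift}, shifting the noise by~$h$ costs only $o(\|h\|^\alpha)$, even if the shift is applied on an arbitrary Borel set. We can therefore use controls that are piecewise constant in~$\eeta$.

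\subsection{Local contraction}
\begin{proposition}\label{local}
For any $z\in X$, there are $n\ge1$, $r>0$, and $\alpha_0\in(0,1)$ with the following property. For any $\alpha\in(0,\alpha_0]$, there are $\theta\in(0,1)$ and $\delta>0$ such that
\begin{equation}\label{loc}
|\PPPP_nf(u')-\PPPP_nf(u)|\le\theta\,[f]_\alpha\|u'-u\|^\alpha
\end{equation}
whenever $u,u'\in X$ lie within distance~$r$ of~$z$ and $\|u'-u\|\le\delta$.
\end{proposition}

\begin{proof}
Take the integer~$n$ given by~(C) for the point~$z$. Since $C(\KK^n)$ is separable, the infimum~\eqref{rho} with $u=z$ can be taken over a countable family of operators independent of~$\eeta$. By monotone convergence, there are $\e>0$ and operators $R_1,\dots,R_p$ such that
\begin{equation}\label{q}
\int\log q\,\dd\ell_n<0,\qquad q(\eeta):=\e+\min_{1\le i\le p}\bigl\|D_uS_n(z,\eeta)+D_\eeta S_n(z,\eeta)R_i\bigr\|.
\end{equation}
The function $\log q$ is bounded, so $\int q^\alpha\dd\ell_n=1+\alpha\int\log q\,\dd\ell_n+O(\alpha^2)$. We choose $\alpha_0$ so that this quantity is less than~$1$ for $0<\alpha\le\alpha_0$.

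Split $\KK^n$ into Borel sets $\Gamma_1,\dots,\Gamma_p$ so that on~$\Gamma_i$ the minimum is attained at~$R_i$. Put $v=u'-u$. The derivative $DS_n$ is continuous and $\{z\}\times\KK^n$ is compact. Hence, by the mean value theorem, there is $r>0$, not depending on~$\alpha$, such that
\begin{equation}\label{mv}
\|S_n(u',\eeta+R_iv)-S_n(u,\eeta)\|\le q(\eeta)\|v\|
\end{equation}
for $\eeta\in\Gamma_i$ and $u,u'$ within distance~$r$ of~$z$. Extending $f$ to~$H$, we write
\begin{align*}
\PPPP_nf(u')-\PPPP_nf(u)
&=\sum_i\int_{\Gamma_i}\bigl(f(S_n(u',\eeta+R_iv))-f(S_n(u,\eeta))\bigr)\,\dd\ell_n\\
&\quad-\sum_i\int_{\Gamma_i}\bigl(f(S_n(u',\eeta+R_iv))-f(S_n(u',\eeta))\bigr)\,\dd\ell_n.
\end{align*}
By~\eqref{mv}, the first sum is bounded in absolute value by $[f]_\alpha\|v\|^\alpha\int q^\alpha\dd\ell_n$.

To estimate the second, note that the function $f(S_n(u',\cdot))$ has $\alpha$-H\"older seminorm at most $C[f]_\alpha$ in a neighbourhood of~$\KK^n$, where neither~$C$ nor the neighbourhood depends on $u'\in X$. Extend it from this neighbourhood to~$E^n$. The ranges of the operators~$R_i$ span a finite-dimensional space along which $\ell_n$ is continuous. By assertions (b) and~(c) of Lemma~\ref{shift}, the second sum is $[f]_\alpha\,o(\|v\|^\alpha)$ as $v\to0$, uniformly in~$f$ and~$u'$. This proves~\eqref{loc}.
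\end{proof}

\subsection{Proof of Theorem~\ref{main}}
{\it Step 1. Doeblin--Fortet inequality}. Cover $X$ by finitely many open balls with centres~$z$ and radii $r(z)/2$, and let $\alpha$ be the least of the corresponding numbers~$\alpha_0$. We obtain $\theta<1$, $\delta>0$, and $N\ge1$ such that any pair $u,u'\in X$ with $\|u-u'\|\le\delta$ satisfies~\eqref{loc} for some $n\le N$. Put $a_k=[\PPPP_kf]_\alpha$. Since $\osc\PPPP_kf\le\osc f$, we have
$$
a_k\le\max\Bigl\{\theta\max_{1\le n\le N}a_{k-n},\ \delta^{-\alpha}\osc f\Bigr\},\quad k\ge N.
$$
As $S$ is Lipschitz on $X\times\KK$, we also have $a_k\le C^ka_0$. It follows by induction that
\begin{equation}\label{DFi}
[\PPPP_kf]_\alpha\le C_1\theta^{\lfloor k/N\rfloor}[f]_\alpha+\delta^{-\alpha}\osc f,\quad k\ge0.
\end{equation}
In particular, $[\PPPP_kf]_\alpha\le C_2[f]_\alpha$ for all~$k$.

\smallskip
{\it Step 2. Decay of the oscillation}. Let $[f]_\alpha\le1$ and $f_k=\PPPP_kf$. The numbers $M_k=\max f_k$ decrease to a limit~$M$, and the numbers $\min f_k$ increase to a limit~$M'$. Let $x_k$ and~$x_k'$ be points of maximum and minimum of~$f_k$. We restrict $k$ to a subsequence along which they converge to some points $u$ and~$u'$.

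Given $\e>0$, take $n,\zzeta,\zzeta'$ from~(B) and set $y=S_n(u,\zzeta)$, $y'=S_n(u',\zzeta')$. Since $\zzeta$ lies in the support of~$\ell_n$, there is $p>0$ such that, for large~$k$, we have $\|S_n(x_k,\eeta)-y\|<\e$ with probability at least~$p$. Therefore
$$
M_k=\PPPP_nf_{k-n}(x_k)\le(1-p)M_{k-n}+p\bigl(f_{k-n}(y)+C_2\e^\alpha\bigr),
$$
whence $\liminf f_{k-n}(y)\ge M-C_2\e^\alpha$. In the same way, $\limsup f_{k-n}(y')\le M'+C_2\e^\alpha$. As $\|y-y'\|<\e$, we get $M-M'\le3C_2\e^\alpha$. Thus $\osc f_k\to0$. The convergence is uniform in~$f$, because the set $\{[f]_\alpha\le1\}$ is compact in $C(X)$ modulo constants and the operators $\PPPP_k$ do not increase the oscillation.

\smallskip
{\it Step 3. Conclusion}. Applying~\eqref{DFi} to~$f_k$, we find~$k$ such that
$$
[\PPPP_{2k}f]_\alpha\le C_1C_2\theta^{\lfloor k/N\rfloor}+\delta^{-\alpha}\osc f_k\le\tfrac12\quad\text{whenever $[f]_\alpha\le1$}.
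$$
Iteration gives~\eqref{gap}. A stationary measure~$\mu$ exists by compactness of~$X$. For any $\lambda\in\PP(X)$, the integrals of $f$ against $\PPPP_k^*\lambda$ and~$\mu$ differ by at most $\osc\PPPP_kf$. This yields~\eqref{mix} and the uniqueness of~$\mu$.\qed

\section{Abnormal sequences}\label{s3}
Throughout this section, the operators $D_uS$ are compact on $X\times\KK$.

\subsection{Proof of Theorem~\ref{dual}}\label{s3.1}
{\it Step 1. Compactness}. Endow the balls $\{\|w_k\|\le e^{\kappa k}\}$, $k\ge0$, with the weak topology. Their product with~$\Omega$ is a compact metrisable space. For $m\ge1$, let $\WW_m$ be the set of its points $(\omega,\{w_k\})$ such that $\|w_0\|=1$ and \eqref{abn} holds for $1\le k\le m$.

This set is closed. Indeed, relations~\eqref{abn} pass to the limit because $A_k$ and~$B_k$ are norm-continuous in~$\omega$. The condition $\|w_0\|=1$ does so because $w_0=A_1^*w_1$ and $A_1^*$ is compact. Hence the projections $G_m\subset\Omega$ of the sets~$\WW_m$ are compact and decrease to the projection of $\WW=\bigcap_m\WW_m$, which is~$G^\kappa$.

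\smallskip
{\it Step 2. Duality}. Fix $\omega$ and~$n$, and abbreviate $A=D_uS_n$, $B=D_\eeta S_n$. Let $\Pi$ be the orthogonal projection onto the closure of~$B\EE^n$. It is a strong limit of orthogonal projections~$\Pi_j$ onto finite-dimensional subspaces of~$B\EE^n$. Each operator $\Pi_jA$ has the form $-BR$ with $R$ as in~\eqref{rho}, and $\Pi_jA\to\Pi A$ in norm, since $A$ is compact. Thus
$$
\rho_n\le\|(\Id-\Pi)A\|=\|A^*(\Id-\Pi)\|.
$$
Suppose that $\rho_n>0$. A compact operator attains its norm, so there is a unit vector $w_n\perp B\EE^n$ with $\|A^*w_n\|\ge\rho_n$. Define $w_{k-1}=A_k^*w_k$ for $k=n,\dots,1$. Since $B(h_1,\dots,h_n)=\sum_kA_n\cdots A_{k+1}B_kh_k$, relations~\eqref{abn} hold for $k\le n$, and $\|w_0\|\ge\rho_n$.

\smallskip
{\it Step 3. Counting}. We use the argument of the Pliss lemma~\cite{Pli}. Put
$$
a_k=\log\|w_k\|-\kappa k,\qquad a_j^*=\max_{j\le k\le n}a_k.
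$$
Since the norms of~$A_k$ are bounded, $a_j-a_{j+1}\le C_0$ for a constant $C_0>0$. If $a_j^*>a_{j+1}^*$, then $a_j^*=a_j$, so that $a_j^*-a_{j+1}^*\le C_0$. If, in addition, $j\le n-m$, then the vectors $w_{j+k}/\|w_j\|$, $0\le k\le m$, show that $T^j\omega\in G_m$. Consequently,
$$
\log\rho_n+\kappa n\le a_0-a_n\le a_0^*-a_n^*\le C_0\Bigl(m+\sum_{j=0}^{n-1}\mathbf 1_{G_m}(T^j\omega)\Bigr).
$$
The resulting bound is trivially true when $\rho_n=0$. Fixing $u_0=u$ and integrating, we obtain
$$
\frac1n\int\log\rho_n(u,\eeta)\,\ell_n(\dd\eeta)\le-\kappa+\frac{C_0m}{n}+C_0\,\IP_{\mu_n}(G_m),\qquad\mu_n=\frac1n\sum_{j=0}^{n-1}\PPPP_j^*\delta_u.
$$
A subsequence of $\{\mu_n\}$ converges weakly to a stationary measure~$\mu$. Along it, $\limsup\IP_{\mu_n}(G_m)\le\IP_\mu(G_m)$, because $G_m$ is closed. Finally, $\IP_\mu(G_m)\to\IP_\mu(G^\kappa)=0$ as $m\to\infty$. Choosing first~$m$ and then~$n$, we arrive at~\eqref{C}.\qed

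\subsection{A Lipschitz estimate modulo finite dimension}
We need the following part of Ruelle's multiplicative ergodic theorem \cite[Section~2]{Rue}. {\sl Let $T$ be a measure-preserving map of a probability space, and let $A(\omega)$ be a bounded measurable family of compact operators in~$H$. Then, for almost every~$\omega$ and every $c\in\R$, the vectors $y\in H$ such that
$$
\limsup_{k\to\infty}k^{-1}\log\|A(T^{k-1}\omega)\cdots A(\omega)y\|<c
$$
form a closed subspace of finite codimension.}

\begin{lemma}\label{lip}
Let $S$ be of class~$C^2$ near $X\times\KK$, and let $\mu$ be a stationary measure. For $\IP_\mu$-almost every~$\omega$, there are a number~$C(\omega)$ and an orthogonal projection $Q=Q(\omega)$ in~$H$ with finite-dimensional kernel such that the following holds. If $\omega'\in\Omega$ satisfies $\eta_k'=\eta_k$ for $k\ge2$, and $\{w_k'\}$ is an abnormal sequence for~$\omega'$ with $\|w_k'\|\le e^k$, then
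\begin{equation}\label{lipest}
\|Qw_1'\|\le C(\omega)\|u_1'-u_1\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$ be a Lipschitz constant for $S$ and~$D_uS$ on $X\times\KK$. Writing $A_k'=A_k(\omega')$, we have
$$
\|A_k'-A_k\|\le\Lambda^{k-1}\|u_1'-u_1\|,\quad k\ge2.
$$
Apply Ruelle's theorem at the point~$T\omega$, and then the uniform boundedness principle. For almost every~$\omega$, we get a closed subspace $Y\subset H$ of finite codimension such that the vectors $y_1=y$, $y_k=A_ky_{k-1}$ satisfy
$$
\|y_k\|\le C_1(\omega)(2e\Lambda)^{-k}\|y\|\quad\text{for $y\in Y$, $k\ge1$}.
$$
By~\eqref{abn}, $(w_{k-1}',y_{k-1})-(w_k',y_k)=(w_k',(A_k'-A_k)y_{k-1})$. For $y\in Y$ we have $(w_k',y_k)\to0$, so that summation over $k\ge2$ gives
$$
|(w_1',y)|\le\sum_{k=2}^\infty e^k\Lambda^{k-1}\|u_1'-u_1\|\,\|y_{k-1}\|\le C(\omega)\|u_1'-u_1\|\,\|y\|.
$$
It remains to take for~$Q$ the projection onto~$Y$.
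\end{proof}

\section{Applications}\label{s4}
\subsection{Parabolic equations satisfying H\"ormander's condition}
Let $H^s$ be the Sobolev spaces of vector functions on a flat torus, and let $L=-a\Delta$, where $a$ is a constant matrix with positive definite symmetric part. When $a$ is a scalar, we also allow the subspaces of divergence-free fields with zero mean value. Consider the equation
\begin{equation}\label{PDE}
\dot u=Z(u)+\eta(t),\qquad Z(u)=-Lu+F(u).
\end{equation}
Fix a finite-dimensional space $\HH\subset H^\infty:=\bigcap_sH^s$ and put $E=L^2(J,\HH)$. We assume that $\eta(k-1+t)=\eta_k(t)$ for $t\in[0,1)$, where $\eta_k$ are i.i.d.\ random variables in~$E$ whose law~$\ell$ has a compact support~$\KK$. The phase space is $H=H^{s_0}$, where $s_0$ is such that the next two conditions hold.
\begin{description}
\item[(P$_1$) Smoothness.] {\sl For every real $s\ge s_0$, the map $F:H^s\to H^{s-1}$ is infinitely differentiable and is bounded on bounded sets together with each of its derivatives.}
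\item[(P$_2$) Dissipativity.] {\sl There is $R_0>0$ with the following property. For any bounded set of initial data in~$H$ and all forces with $\eta_k\in\KK$, the solutions are global and uniformly bounded in~$H$, and they satisfy $\|u(t)\|\le R_0$ after a time depending only on that set.}
\end{description}
By a \emph{vector field} we mean a map~$g$ which, for some $m\ge0$ and all $s\ge s_0$, acts from $H^{s+m}$ to~$H^s$ and is smooth in the sense of~(P$_1$). The map~$Z$ and the constants $\varphi\in\HH$ are vector fields, and so is the bracket $[g_1,g_2]=Dg_2\,g_1-Dg_1\,g_2$ of two vector fields. Let $\LLLL$ be the smallest vector space that contains~$\HH$ and is invariant under the operations $[Z,\cdot\,]$ and $[\varphi,\cdot\,]$, $\varphi\in\HH$. It is spanned by countably many fields.
\begin{description}
\item[(P$_3$) H\"ormander's condition.] {\sl For any $u\in H^\infty$, the space $\{g(u):g\in\LLLL\}$ is dense in~$H$.}
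\item[(P$_4$) Continuity of the noise.] {\sl There is a closed interval $I\subset J$ of positive length such that $\ell$ is continuous along a subspace~$\EE$ whose closure in~$E$ contains all functions supported in~$I$.}
\end{description}
Let $X$ be the closure in~$H$ of the set of all values $u(k)$, $k\ge1$, of solutions with $\|u(0)\|\le R_0$ and $\eta_k\in\KK$. By parabolic smoothing, $X$ is bounded in each~$H^s$, and hence is compact in~$H$. It is invariant under the time-one map~$S$ and absorbs every bounded subset of~$H$ in finitely many steps. In particular, it carries all stationary measures.

\begin{theorem}\label{horm}
Conditions {\rm(P$_1$)--(P$_4$)} imply {\rm(A)} and {\rm(C)}. If {\rm(B)} also holds, then \eqref{PDE} has a unique stationary measure on~$H$, and inequalities \eqref{gap}, \eqref{mix} are valid.
\end{theorem}

We shall use some standard facts about~\eqref{PDE}. They follow from Duhamel's formula, the bound $\|e^{-tL}\|_{\LL(H^s,H^{s+r})}\le Ct^{-r/2}$ for $t\le1$, the singular Gronwall lemma, and the implicit function theorem; see~\cite[Chapters~3 and~7]{Hen}.

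For each $s\ge s_0$, the solution $u\in C(J,H^s)$ is a smooth function of $(u_0,\eta)$ in a neighbourhood of $X\times\KK$ in $H^s\times E$. For data in $X\times\KK$, it belongs to $W^{1,2}(J,H^s)$. The propagator $U(t,\tau)$ of the equation $\dot v=DZ(u(t))v$ is strongly continuous and bounded in~$H^s$, uniformly with respect to such data. The operator $D_uS=U(1,0)$ maps $H$ boundedly to $H^{s_0+1/2}$ and is therefore compact. The propagators of two solutions $u,u'$ satisfy
\begin{equation}\label{UU}
\|U'(1,t)-U(1,t)\|_{\LL(H)}\le C\|u'-u\|_{C(J,H)},\quad t\in J.
\end{equation}
The derivative of~$u$ with respect to~$\eta$ in the direction $\xi\in E$ is
\begin{equation}\label{vxi}
v_\xi(t)=\int_0^tU(t,\tau)\xi(\tau)\,\dd\tau.
\end{equation}
Finally, if $w(t)=U(1,t)^*p$ with $p\in H$, and $y\in W^{1,2}(J,H^{s_0+2})$, then Duhamel's formula for~$y$ on $[t,1]$ shows that $(w,y)\in W^{1,2}(J)$ and
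\begin{equation}\label{der}
\frac{\dd}{\dd t}(w,y)=\bigl(w,\dot y-DZ(u)y\bigr).
\end{equation}

\subsection{Proof of Theorem~\ref{horm}}
Hypothesis~(A) has just been noted. By Theorems~\ref{main} and~\ref{dual}, it suffices to prove that $\IP_\mu(G^1)=0$ for any stationary measure~$\mu$.

\smallskip
{\it Step 1. Reduction}. Take $\kappa=1$ in Section~\ref{s3.1}. The projection $\WW\to G^1$ is a continuous surjection of compact metric spaces, and hence has a Borel right inverse; see~\cite[Section~I.4]{Par}. We thus obtain an abnormal sequence $\{w_k(\omega)\}$ with $\|w_k\|\le e^k$ such that $\|w_0\|=1$ on~$G^1$. We set it equal to zero outside~$G^1$. The weak and strong Borel structures of~$H$ coincide, so the maps $w_k:\Omega\to H$ are Borel. Put $w(t)=U(1,t)^*w_1$ for $t\in J$. This function is weakly continuous, and $w_0=U(t,0)^*w(t)$.

Denote by $\NN$ the vector space of those fields~$g$ for which, $\IP_\mu$-almost surely,
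\begin{equation}\label{orth}
\bigl(w(t),g(u(t))\bigr)=0\quad\text{for all $t\in I$}.
\end{equation}
We shall prove that $\LLLL\subset\NN$. Since $\LLLL$ is countably spanned, (P$_3$) will then give $w(t)=0$ on~$I$ almost surely. Hence $w_0=0$ almost surely, that is, $\IP_\mu(G^1)=0$.

By \eqref{abn} and~\eqref{vxi}, we have $\int_J(w(t),\xi(t))\,\dd t=0$ for $\xi\in\EE$. By~(P$_4$), this holds for all $\xi\in E$ supported in~$I$. Thus $\HH\subset\NN$. It remains to show that $\NN$ is invariant under both types of brackets. Fix $g\in\NN$, let $m$ be its loss of derivatives, and put $\sigma=s_0+m+1$.

\smallskip
{\it Step 2. Gain of regularity in time}. Let $\omega$ satisfy the conclusion of Lemma~\ref{lip}. Let $\omega'\in\Omega$ differ from~$\omega$ only in the coordinate~$\eta_1$, and let \eqref{orth} hold for~$\omega'$. Objects associated with~$\omega'$ are marked by a prime. We claim that the function
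$$
\Phi(t)=\bigl(w'(t),g(u'(t))-g(u(t))\bigr)
$$
satisfies the inequality
\begin{equation}\label{gain}
\|\Phi\|_{W^{1,2}(I)}\le Cd,\qquad d:=\|u'-u\|_{C(J,H^\sigma)}.
\end{equation}
Here and below, $C$ may depend on $\omega$ and~$g$, but not on~$\omega'$.

Put $y(t)=g(u(t))$, so that $y\in W^{1,2}(J,H^{s_0+2})$. Clearly, $\|\Phi\|_{C(I)}\le Cd$. By~\eqref{orth} for~$\omega'$, we have $\Phi=-(w',y)$ on~$I$. Let $p=(\Id-Q)w_1'$, and write
$$
w'(t)=U(1,t)^*p+r(t),\qquad r(t)=\bigl(U'(1,t)-U(1,t)\bigr)^*w_1'+U(1,t)^*Qw_1'.
$$
By \eqref{UU} and~\eqref{lipest}, $\|r(t)\|\le Cd$. Applying~\eqref{der} to each of the two trajectories and subtracting, we get
$$
\frac{\dd}{\dd t}(r,y)=\bigl(r,\dot y-DZ(u)y\bigr)-\bigl(w',(DF(u')-DF(u))y\bigr).
$$
Hence $\|(r,y)\|_{W^{1,2}(I)}\le Cd$. The remaining term
$$
\bigl(U(1,\cdot)^*p,y\bigr)=-\Phi-(r,y)
$$
is bounded by $Cd$ in $C(I)$. Since $p\in\Ker Q$, it lies in a finite-dimensional subspace of $W^{1,2}(I)$ that depends only on $\omega$ and~$g$. All norms on that subspace are equivalent, and \eqref{gain} follows.

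\smallskip
{\it Step 3. Differentiation with respect to the force}. Let $\Omega_0\subset\Omega$ be a Borel set of full measure on which both~\eqref{orth} and the conclusion of Lemma~\ref{lip} hold. By Fubini's theorem, for almost every $(u_0,\eta_2,\eta_3,\dots)$ the section $\Gamma=\{\eta_1:\omega\in\Omega_0\}\subset\KK$ has full $\ell$-measure. Fix such a sequence, and regard $w_1$ as a function of $\eta=\eta_1$, extended by zero outside~$\KK$.

Let $\EE_*$ be a countable dense subset of~$\EE$, and let $\xi\in\EE_*$. Apply Lemma~\ref{shift}(a) to the map $(\mathbf 1_\Gamma,w_1)$ and pass to an almost everywhere convergent subsequence. We find non-zero numbers $s_j\to0$ such that, for $\ell$-almost every $\eta\in\Gamma$,
\begin{equation}\label{good}
\eta+s_j\xi\in\Gamma\ \text{ for large $j$},\qquad w_1(\eta+s_j\xi)\to w_1(\eta).
\end{equation}
Fix $\eta\in\Gamma$ for which this holds for all $\xi\in\EE_*$, and use~\eqref{gain} with $\eta_1'=\eta+s_j\xi$. It gives $|\Phi(t')-\Phi(t)|\le Cd\,|t'-t|^{1/2}$ for $t,t'\in I$. We divide by~$|s_j|$ and let $j\to\infty$. In view of \eqref{UU} and~\eqref{good}, the function
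$$
h_\xi(t)=\bigl(w(t),Dg(u(t))v_\xi(t)\bigr)
$$
satisfies
\begin{equation}\label{holder}
|h_\xi(t')-h_\xi(t)|\le C|t'-t|^{1/2}\|v_\xi\|_{C(J,H^\sigma)},\quad t,t'\in I.
\end{equation}
The constant does not depend on~$\xi$, and both sides are continuous in $\xi\in E$. By~(P$_4$), inequality~\eqref{holder} therefore holds for every $\xi\in E$ supported in~$I$.

\smallskip
{\it Step 4. Brackets with the forced directions}. Let $\varphi\in\HH$, let $t$ be an interior point of~$I$, and take $\xi=\e^{-1}\mathbf 1_{[t,t+\e]}\varphi$ and $t'=t+\e$. By~\eqref{vxi}, we have $v_\xi(t)=0$. As $\e\to0$, the norm $\|v_\xi\|_{C(J,H^\sigma)}$ stays bounded, and $v_\xi(t+\e)\to\varphi$ in~$H^\sigma$. Passing to the limit in~\eqref{holder}, we conclude that
\begin{equation}\label{goh}
\bigl(w(t),Dg(u(t))\varphi\bigr)=0\quad\text{for all $t\in I$, $\varphi\in\HH$},
\end{equation}
the endpoints being included by continuity. The set of~$\omega$ satisfying~\eqref{goh} is Borel, and by Fubini's theorem it has full measure. Thus $[\varphi,g]=Dg\,\varphi\in\NN$.

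\smallskip
{\it Step 5. Bracket with the drift}. Differentiating~\eqref{orth} with the help of~\eqref{der} and~\eqref{PDE}, we obtain
$$
\bigl(w,[Z,g](u)\bigr)+\bigl(w,Dg(u)\eta\bigr)=0\quad\text{almost everywhere on $I$}.
$$
The second term vanishes by~\eqref{goh}, since $\eta(t)\in\HH$. The first is continuous in~$t$, so that $[Z,g]\in\NN$. This completes the proof.\qed

\subsection{Navier--Stokes system and Ginzburg--Landau equation}
We now prove Theorem~\ref{MT}. Both equations have the form~\eqref{PDE}; for~\eqref{NS}, one first applies the Leray projection. We take $s_0=2$ and $\EE=\lspan\{e_j\}$.

\smallskip
{\it Step 1. Conditions {\rm(P$_1$)}, {\rm(P$_2$)}, {\rm(P$_4$)}, and~{\rm(B)}}. Condition~(P$_1$) holds because $H^s$ is an algebra for $s\ge2$, and (P$_4$) holds with $I=J$. Condition~(P$_2$) is the usual dissipative estimate in~$H^2$; see \cite[Chapter~2]{KS-book} and \cite[Sections~4.1 and~7.4]{KNS}. The set~$\KK$ is the product of the supports of the terms in~\eqref{series}, so it is compact and contains the origin. Unforced solutions tend to zero in~$L^2$. For those issued from the compact set~$X$, this implies $u(k)\to0$ in~$H^2$, which gives~(B).

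\smallskip
{\it Step 2. Condition {\rm(P$_3$)}}. Suppose that $F$ is a polynomial of degree $n\ge2$ and $\zeta\in\LLLL$ is a constant field. Taking successive brackets of $[Z,\zeta]=-DZ\,\zeta$ with $\varphi_1,\dots,\varphi_{n-1}\in\HH$, we see that $\LLLL$ contains the constant field $D^nF(\zeta,\varphi_1,\dots,\varphi_{n-1})$.

For~\eqref{NS}, this field is, up to sign, the Leray projection of $\langle\zeta,\nabla\rangle\varphi_1+\langle\varphi_1,\nabla\rangle\zeta$. It is known that, starting from our four modes, this operation and linear combinations generate all divergence-free trigonometric polynomials with zero mean value; see \cite{AS,HM06} and \cite[Section~6]{KNS}.

For~\eqref{CGL}, we have $n=2m+1$. Taking $\varphi_1=\varphi$ and $\varphi_2=\dots=\varphi_{2m}=1$, we obtain a non-zero real multiple of
$$
i\bigl((m+1)\zeta+m\bar\zeta\,\bigr)\varphi.
$$
If $\psi\in\LLLL$ is a real-valued function and $\varphi\in\HH$, it follows that $i\psi\varphi\in\LLLL$. Using the same formula for the pair $(i\psi\varphi,1)$, we get $\psi\varphi\in\LLLL$. By induction, $\LLLL$ contains all complex trigonometric polynomials.

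Thus Theorem~\ref{horm} applies in both cases. Since $X$ absorbs bounded sets, we obtain~\eqref{mixPDE}.

\smallskip
{\it Step 3. Truncated series}. The law of the truncated series is supported in~$\KK$, contains the origin in its support, and is continuous along $\EE_N=\lspan\{e_1,\dots,e_N\}$. Hence $X$ is still invariant and absorbing, and (A), (B) remain valid.

Given $z\in X$, take $n$, $\e$, and $R_1,\dots,R_p$ as in~\eqref{q}. The ranges of the~$R_i$ lie in $\EE_N^n$ for large~$N$. With these objects fixed, $\log q$ is a continuous function of $(z,\eeta)\in X\times\KK^n$, and the series~\eqref{series} converges uniformly in~$E$. Therefore the inequality in~\eqref{q} persists for the truncated noise, for all large~$N$ and all initial points near~$z$. By compactness of~$X$, Hypothesis~(C) holds for $N\ge N_0$, and Theorem~\ref{main} applies.\qed

\section{Sharpness of the hypotheses}\label{s5}
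\subsection{A converse to the main theorem}
The strict inequality in~\eqref{C} cannot be relaxed, as the noiseless map $u\mapsto u-u^3$ on $[-\frac12,\frac12]$ shows. For finite-dimensional noise, there is a full converse.

\begin{proposition}\label{converse}
Let $\dim E<\infty$, let $\ell$ be absolutely continuous, and let $\EE=E$. Suppose that $S:H\times E\to H$ is analytic, $D_uS$ is compact, and $S_m(O\times\KK^m)\subset X$ for some $m\ge1$ and some neighbourhood~$O$ of~$X$. Then \eqref{gap} holds for some $\alpha\in(0,1)$ and $C,\gamma>0$ if and only if {\rm(B)} and {\rm(C)} hold.
\end{proposition}

\begin{proof}
We only need to derive~(C) from~\eqref{gap}. Fix $u\in X$, a unit vector $v\in H$, and $n\ge m$. For $f:H\to\R$ with $[f]_\alpha\le1$ and small $t>0$, inequality~\eqref{gap} and the assumption on~$O$ give
\begin{equation}\label{off}
|\PPPP_nf(u+tv)-\PPPP_nf(u)|\le C_1e^{-\gamma n}t^\alpha.
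\end{equation}
The analytic map $\Psi=S_n(u,\cdot)$ attains its maximal rank~$r$ on an open set of full Lebesgue measure in~$E^n$. Let $\Gamma$ be a compact subset of that set. By the constant rank theorem, $\Gamma$ is a finite union of compact sets~$\Gamma_i$, near each of which $\Psi$ is a submersion onto an $r$-dimensional submanifold $M_i\subset H$. Two such manifolds have the same tangent space at every density point of their intersection. Hence, for almost every $\eeta\in\Gamma$, all the manifolds~$M_i$ passing through $\Psi(\eeta)$ have the tangent space $\Ran D\Psi(\eeta)$ there. For such~$\eeta$,
$$
\liminf_{t\to0^+}t^{-1}\dist\bigl(S_n(u+tv,\eeta),\Psi(\Gamma)\bigr)\ge d_n(\eeta):=\dist\bigl(D_uS_n(u,\eeta)v,\Ran D\Psi(\eeta)\bigr).
$$
Use~\eqref{off} with $f=\dist(\cdot,\Psi(\Gamma))^\alpha$. The contribution of the complement of~$\Gamma$ is at most $C_nt^\alpha(1-\ell_n(\Gamma))$ in absolute value. Applying Fatou's lemma and then letting $\ell_n(\Gamma)\to1$, we get $\int d_n^\alpha\,\dd\ell_n\le C_1e^{-\gamma n}$.

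Thus, with $\kappa=\gamma/(2\alpha)$, we have $e^{\kappa n}d_n\to0$ almost surely. Any abnormal sequence with $\|w_n\|\le e^{\kappa n}$ satisfies
$$
|(w_0,v)|=|(w_n,D_uS_n\,v)|\le e^{\kappa n}d_n.
$$
Letting $v$ run over a countable dense subset of the unit sphere, we conclude that $\IP_{\delta_u}(G^\kappa)=0$ for every $u\in X$. Theorem~\ref{dual} now gives~(C).
\end{proof}

\subsection{Controllability at one point is not sufficient}
For a dissipative system in a finite-dimensional space, it is enough that $D_\eta S$ be surjective at the equilibrium; cf.~\cite{Shi}. One might hope that Corollary~\ref{cor}(a) likewise remains true when the image is dense for a single value of the noise. For smooth maps this is false.

\begin{proposition}
There are a $C^\infty$ map $S:H\times E\to H$ with compact derivative~$D_uS$, a noise of the form~\eqref{series}, and a compact invariant set~$X$ such that $S(u,0)=0$ and $D_\eta S(u,0)$ has dense image for every $u\in H$, but the stationary measure is not unique.
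\end{proposition}

\begin{proof}
Let $H=E=\R\times l^2(\Z)$, with elements $u=(z,x)$ and $\eta=(s,y)$. For the noise, we take $s$ and $2^{|j|}y_j$, $j\in\Z$, to be independent, with a common Lipschitz density that is supported in $[-1,1]$ and positive at the origin.

Choose $\chi\in C_0^\infty(-1,1)$ with $\sum_j\chi(t-j)^2\equiv1$. For $s\ne0$, define a unit vector and a number by
$$
n(s)=\bigl(\chi(\log|s|-j)\bigr)_{j\in\Z},\qquad a(s)=\exp(-\log^4|s|),
$$
and set $n(0)=0$, $a(0)=0$. Let $\Theta$ be the diagonal operator with entries~$e^{-j^2}$. Near the origin, the $k$-th derivative of $n(s)$ is $O(|s|^{-k})$ and involves only the indices with $|j-\log|s||<1$. Hence $\Theta n(s)$, $n(s)\otimes\Theta n(s)$, and $a(s)\Theta^{-1}n(s)$ are smooth functions vanishing to infinite order at $s=0$. For a large number~$M$, put
\begin{gather*}
r(u)=a(z)\bigl(x,\Theta^{-1}n(z)\bigr),\\
S(u,\eta)=\Bigl(s,\ \Theta y+\bigl(\tanh(Mr(u))-(y,n(s))\bigr)\Theta n(s)\Bigr).
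\end{gather*}
This map is smooth, $D_uS$ has rank at most one, $S(u,0)=0$, and $D_\eta S(u,0)=1\oplus\Theta$. The closure~$X$ of $S(H\times\KK)$ is compact and invariant.

Along a trajectory, the numbers $r_k=r(u_k)$ satisfy
$$
r_k=a(s_k)\tanh(Mr_{k-1}).
$$
The non-empty compact set $X\cap\{r=0\}$ is invariant and so carries a stationary measure. On the other hand, take $u_0\in X$ with $r_0>0$ and put $\beta_k=(-\log(Mr_k))^+$. Since $\tanh t\ge\frac12\min(t,1)$ for $t\ge0$, we have
$$
\beta_k\le\bigl(\beta_{k-1}+\log^4|s_k|+\log2-\log M\bigr)^+.
$$
For large~$M$, the sequence $\{\beta_k\}$ is thus dominated by a reflected random walk with negative drift, and its laws are tight. Any limit point of the Ces\`aro means of $\DD(u_k)$ is therefore a stationary measure concentrated on $\{r>0\}$.
\end{proof}

\section{Appendix: shifts of measures}
\begin{lemma}\label{shift}
Let $\lambda$ be a finite Borel measure on a Banach space~$E$ that is continuous along every vector of a finite-dimensional subspace~$E_0$. Then the following assertions hold as $h\to0$ in~$E_0$.
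\begin{itemize}
\item[\bf(a)] For any Borel map~$W$ from $E$ to a separable metric space, $W(\cdot+h)\to W$ in $\lambda$-measure.
\item[\bf(b)] For any Borel set~$\Gamma$, the measure $\mathbf 1_\Gamma\lambda$ is also continuous along~$E_0$.
\item[\bf(c)] For any $\alpha\in(0,1)$,
$$
\sup_{[\psi]_\alpha\le1}\biggl|\int_E\bigl(\psi(\eta+h)-\psi(\eta)\bigr)\,\lambda(\dd\eta)\biggr|=o(\|h\|_E^\alpha).
$$
\end{itemize}
\end{lemma}

\begin{proof}
Expanding $h$ in a basis of~$E_0$, we see that $|\tau_h\lambda-\lambda|\to0$.

(a) By Lusin's theorem, for any $\e>0$ the map~$W$ is uniformly continuous on a compact set~$K$ with $\lambda(E\setminus K)<\e$. Both $\eta$ and $\eta+h$ belong to~$K$ for all~$\eta$ outside a set of measure at most $2\e+|\tau_h\lambda-\lambda|$.

(b) We have $|\tau_h(\mathbf 1_\Gamma\lambda)-\mathbf 1_\Gamma\lambda|\le|\tau_h\lambda-\lambda|+\lambda((\Gamma+h)\triangle\Gamma)$, and the last term tends to zero by~(a).

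(c) The function $\phi(\eta)=\psi(\eta+h)-\psi(\eta)$ is bounded by $\|h\|_E^\alpha$. For any integer $N\ge1$,
$$
N\int\phi\,\dd\lambda=\int\bigl(\psi(\eta+Nh)-\psi(\eta)\bigr)\,\lambda(\dd\eta)+\sum_{j=0}^{N-1}\int\phi\,\dd(\lambda-\tau_{jh}\lambda).
$$
Consequently,
$$
\|h\|_E^{-\alpha}\biggl|\int\phi\,\dd\lambda\biggr|\le N^{\alpha-1}\lambda(E)+\max_{j<N}|\tau_{jh}\lambda-\lambda|.
$$
Let first $h\to0$ and then $N\to\infty$.
\end{proof}

\end{document}
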